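# On soliton resolution for NLS with a periodic potential and a generic nonlinearity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $iu_t-hu+\beta(x,|u|^2)u=0$ in $\mathbb R^d$, $d\ge3$, where $h=-\Delta+P$ has a smooth separable periodic potential and $\beta$ is periodic in $x$. For a residual set of nonlinearities, every bounded solution approaches finite sums of standing waves as $t\to\infty$, up to a remainder which tends to $0$ in $L^q$. No smallness, symmetry, spectral condition or Fermi golden rule is assumed. If $d\ge7$, or if $d\ge5$ and $P$ is constant, the remainder is a linear wave up to $o(1)$ in $H^1$.

## §1 Introduction

Let $d\ge3$ and $h=-\Delta+P(x)$. Our subject is the long time behaviour of solutions of arbitrary size of
$$iu_t-hu+\beta(x,|u|^2)u=0,\qquad (t,x)\in\mathbb R\times\mathbb R^d,\tag{1.1}$$
with $P$ and $\beta$ periodic in $x$. A *bound state* is a nonzero $\phi\in H^1\cap L^\infty$ such that $e^{i\omega t}\phi$ solves (1.1) for some real $\omega$.

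Let $\mathcal B$ be the Fréchet space of real $b\in C^\infty(\mathbb T^d\times\mathbb R)$ which vanish for $s\le0$ and satisfy $\|b\|_m:=\max_{|\alpha|\le m}\sup\langle s\rangle^m|\partial^\alpha b(x,s)|<\infty$ for all $m$. The hypotheses are these.

**(H1)** $P(x)=P_1(x_1)+\dots+P_d(x_d)$, with each $P_j$ real, smooth and of period $1$.

**(H2)** $\beta=\beta_*+b$ with $b\in\mathcal B$. Here $\beta_*\in C^\infty(\mathbb T^d\times[0,\infty),\mathbb R)$ is fixed and $\beta_*(x,0)=0$.

**(H3)** $u\in C([0,\infty),H^1)$ solves (1.1), $\sup_t\|u(t)\|_{H^1}<\infty$, and one of the following holds:

- (a) $d=3$ and (1.2) holds with $0\le\gamma<2$;
- (b) $d=5$, $P$ is constant and (1.2) holds with $\gamma=0$;
- (c) $\sup_t\|u(t)\|_{L^\infty}<\infty$.

The growth condition in (a) and (b) is
$$|\partial_x^\alpha\partial_s^j\beta_*(x,s)|\lesssim\langle s\rangle^{\gamma-j},\qquad|\alpha|\le1,\ j\le2.\tag{1.2}$$

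**Theorem 1.1.** *Assume (H1)–(H2). There is a dense $G_\delta$ set $\mathcal G\subset\mathcal B$ with the following property. Let $b\in\mathcal G$ and let $u$ satisfy (H3). Then there is $J_0$ such that every sequence $t_n\to\infty$ has a subsequence along which*
$$u(t_n)=\sum_{j=1}^J\phi_j(\cdot-y_n^j)+r_n,\qquad\|r_n\|_{L^q}\to0\ \text{ for }2<q<\tfrac{2d}{d-2}.\tag{1.3}$$
*Here $0\le J\le J_0$, the $\phi_j$ are bound states, $y^j_n\in\mathbb Z^d$, and $|y_n^i-y_n^j|\to\infty$ for $i\ne j$.*

**Theorem 1.2.** *Suppose in addition that $d\ge7$, or that $d\ge5$ and $P$ is constant. Then there is $u_+\in H^1$, depending only on $u$, such that in (1.3)*
$$\|r_n-e^{-it_nh}u_+\|_{H^1}\to0 .$$

The sequence $t_n$ is arbitrary, so these are statements about the full limit $t\to\infty$. For example, in Theorem 1.2 the $H^1$ distance from $u(t)-e^{-ith}u_+$ to the sums of at most $J_0$ bound states tends to $0$.

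By conservation of mass and energy, every $H^1$ solution satisfies (H3) in case (b). The same is true in case (a) if $\beta_*\le0$ or $\gamma<2/3$. So Theorem 1.1 applies to all finite energy solutions of a generic perturbation of the defocusing Gross–Pitaevskii equation in a three dimensional optical lattice. Theorem 1.2 gives soliton resolution in $H^1(\mathbb R^5)$ for all data, for generic periodic saturated nonlinearities.

Our starting point is the paper [CV] of Cuccagna and Visciglia. They prove asymptotic stability of ground states in 1D when the potential has finitely many bands, assuming spectral conditions on the linearization and a Fermi golden rule. They ask about infinitely many bands, where the linearization can have infinitely many eigenvalues. Conditions of this kind are standard in the theory developed in [BP,SW,C2]; see the survey [CM]. Theorems 1.1–1.2 need none of them and are not restricted to a neighbourhood of a soliton. Asymptotic stability comes out as a special case in §7.

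Soliton resolution is known for integrable equations, see for instance [BJM], and for some equations with special structure, such as radial energy critical waves [DKM,JL]. For nonintegrable NLS the closest work is by Tao [T1,T2]. For $d\ge5$ he splits bounded solutions into a linear wave and a part which is asymptotically compact up to finitely many translations. He leaves open whether this part consists of solitons. Komech [Ko] conjectures that the attractor of a generic Hamiltonian equation consists of solitary waves. This is known for special couplings, such as a nonlinearity concentrated at one point [KK].

From [T1,T2] we take the Duhamel formulas from $t=\pm\infty$ and the double Duhamel argument. That generic perturbations make periodic motions radiate goes back to Sigal [Si], and that the nonlinearity spreads the time spectrum is central in [KK].

The new step is Theorem 2.3, which identifies all bounded solutions that neither emit nor absorb radiation. We add to $\beta$ a grid of narrow bumps in the variables $(x,s)$. When $|w(t,x_0)|^2$ crosses the level $s_0$ of a bump, the equation acquires a source concentrated at one point of spacetime, and such a source radiates. We show that the rest of the nonlinearity is too weak at high frequency to cancel this radiation. Hence $|w|$ does not depend on time.

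The results have limits. They do not cover $d=1,2$, where the dispersive decay is not integrable. They give no rate, and they do not assert that individual frequencies or positions converge. Outside the range of Theorem 1.2 we do not prove that the remainder scatters. Finally, they say nothing about a prescribed $\beta$, such as a pure power. Some exceptional set is necessary, since (1.3) fails for the moving solitons of a translation invariant equation.

**Notation.** $\|\cdot\|_{p\to q}$ is the operator norm from $L^p$ to $L^q$. $I$ is a time interval of length $1$, and $\|f\|_{L^r_uY}=\sup_I\|f\|_{L^r(I,Y)}$. The numbers $\lambda,\mu,\Lambda\ge1$ are powers of $2$. The exponent $\theta>0$ may decrease from line to line. We write $F(u)=\beta(x,|u|^2)u$ and $h_j=-\partial_{x_j}^2+P_j$.

## §2 Limit profiles and set up

Adding a constant to $P$ only changes the phase of $u$, so we assume $P_j\ge1$. By the Main Theorem of [C1], $\|e^{-ith_j}\|_{1\to\infty}\lesssim\max(|t|^{-1/2},|t|^{-1/3})$. Hence
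$$\|e^{-ith}\|_{1\to\infty}\lesssim\max(|t|^{-d/2},|t|^{-a}),\tag{2.1}$$
with $a=d/3$ in general and $a=d/2$ for constant $P$.

For $\psi\in C_0^\infty(\mathbb R)$, the semiclassical functional calculus [DS, Ch. 8] gives the kernel estimates
$$|\psi(h/\lambda)(x,y)|+\lambda^{-1/2}|\nabla_y\psi(h/\lambda)(x,y)|\lesssim_n\lambda^{d/2}\langle\lambda^{1/2}(x-y)\rangle^{-n},\tag{2.2}$$
$$\lambda^{-d/2}\psi(h/\lambda)(x,x)\to(2\pi)^{-d}\int\psi(|\xi|^2)\,d\xi\quad\text{uniformly in }x.\tag{2.3}$$
The bound (2.2) holds for all $n$, uniformly on bounded sets of $\psi$. It implies the usual $L^p$ and Bernstein estimates.

When $d=3$, the decay in (2.1) need not be integrable. We improve it by discarding very few frequencies. Fix $\chi\in C_0^\infty(1/8,8)$ with $\chi=1$ on $[1/4,4]$.

**Lemma 2.1.** *For each $N\ge2$ and $\lambda\ge\lambda_0(N)$ there is a selfadjoint operator $\Pi_\lambda$, commuting with $h$ and with lattice translations, with $\|\Pi_\lambda\|_{2\to2}\lesssim1$, such that $A_\lambda=\chi(h/\lambda)\Pi_\lambda$ satisfies*
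$$\|\chi(h/\lambda)-A_\lambda\|_{2\to\infty}\lesssim_N\lambda^{-N},\qquad\|e^{-ith}A_\lambda\|_{1\to\infty}\lesssim_N(\log\lambda)^d|t|^{-7/6}\quad(|t|\ge1).$$

The proof is in §8. For $f\in L^1_uL^1$ the integrals
$$D_\lambda^\pm f(t)=i\int_{\pm\infty}^te^{-i(t-s)h}A_\lambda f(s)\,ds$$
converge absolutely in $L^\infty$. We call a solution $w\in L^\infty(\mathbb R,H^1)$ with $F(w)\in L^\infty_tL^1$ *nonradiating* if
$$A_\lambda w=D_\lambda^+F(w)=D_\lambda^-F(w)\quad\text{for all }N\text{ and all }\lambda\ge\lambda_0(N).\tag{2.4}$$

**Lemma 2.2.** *Assume (H3). Let $t_n\to\infty$ and $y_n\in\mathbb Z^d$. A subsequence of $u(t+t_n,x+y_n)$ converges to a nonradiating solution $w$, in $C_{loc}(\mathbb R,L^2_{loc})$ and weakly in $H^1$ for each $t$. If $a>1$, then also $e^{ith}w(t)\rightharpoonup0$ as $t\to\pm\infty$.*

We call such a $w$ a *limit profile* of $u$.

*Proof.* In all cases $F(u(t))$ is bounded in $L^1\cap L^{6/5}\cap H^{-1}$, and $u_t$ is bounded in $H^{-1}$. Compactness gives a limit $w$ which solves (1.1). For each time the translates of $F(u)$ converge to $F(w)$ weakly in $L^{6/5}$.

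For $f\in C_0^\infty$, Lemma 2.1 shows that $\frac d{dt}\langle e^{ith}A_\lambda u,f\rangle$ is integrable. So $e^{ith}A_\lambda u(t)$ has a weak limit $v^+\in L^2$. With $v^-=A_\lambda u(0)$,
$$\begin{aligned}A_\lambda u(t)&=e^{-ith}v^-+i\int_0^te^{-i(t-s)h}A_\lambda F(u)\,ds\\&=e^{-ith}v^++i\int_{\infty}^te^{-i(t-s)h}A_\lambda F(u)\,ds.\end{aligned}$$
Evaluate at $t+t_n$ and pair with $f(\cdot-y_n)$. The terms with $v^\pm$ tend to $0$ by (2.1) and density. After the shift $s\mapsto s+t_n$, the integrands converge and are $O(\langle t-s\rangle^{-7/6})$. Dominated convergence gives (2.4).

If $a>1$, the same argument works with the identity in place of $A_\lambda$. This gives the last claim. ∎

**Theorem 2.3.** *There is a dense $G_\delta$ set $\mathcal G\subset\mathcal B$ such that, for $b\in\mathcal G$, every nonzero nonradiating solution in $L^\infty(\mathbb R,H^1\cap L^\infty)$ has the form $e^{i\omega t}\phi$ with $\phi$ a bound state.*

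We prove this in §§3–5.

## §3 Spacetime estimates for $h$

A *weight* is a function $W(t,x)\ge0$ such that, for some $M$,
$$\|W(t)\|_{H^1\cap L^\infty}\le M,\qquad\|W(t)-W(s)\|_{L^2}\le M|t-s|^{1/2}.$$
Constants below depend on $W$ only through $M$. If $w$ is bounded in $H^1$ and $w_t$ in $H^{-1}$, then $\min(|w|,1)$ is a weight.

**Lemma 3.1.** *Let $\psi\in C_0^\infty(0,\infty)$, $\|v\|_{L^2}\le1$ and $g=e^{-ith}\psi(h/\lambda)v$. For any weight $W$,*
$$\|Wg\|_{L^2(I,L^2)}+\lambda^{-1/2}\|W\nabla g\|_{L^2(I,L^2)}+\lambda^{-d/4}\|g\|_{L^2(I,L^\infty)}\lesssim\lambda^{-\theta}.$$

*Proof.* Set $q=2+4/d$. Both $g$ and $\lambda^{-1/2}\nabla g$ solve the free Schrödinger equation with data bounded in $L^2$ and source bounded in $L^1(I,L^2)$. By the Strichartz and local smoothing estimates [KT,CS], they are bounded in $L^q(I\times\mathbb R^d)$ and in $L^2(I,H^{1/2}(2Q))$ for every unit cube $Q$. Bernstein's inequality then bounds the third term.

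Both functions are $O(\lambda^{-1/2})$ in $H^{-1}$. By interpolation they are $O(\lambda^{-1/6})$ in $L^2(I\times Q)$.

Call a lattice cube large if $\sup_{t\in I}\|W(t)\|_{L^2(Q)}>\delta$. Sampling $I$ with step $(\delta/2M)^2$ shows that there are $O(\delta^{-4})$ large cubes. On the union $\Omega$ of the other cubes,
$$\|W\|^{d+2}_{L^{d+2}(\Omega)}\lesssim\|W\|_{L^q(\Omega)}^q\lesssim\sum_{Q\subset\Omega}\|W\|_{L^2(Q)}^{4/d}\|W\|^2_{H^1(Q)}\lesssim\delta^{4/d}.$$
Since $\frac1q+\frac1{d+2}=\frac12$, the first two terms are $\lesssim\delta^{-2}\lambda^{-1/6}+\delta^{4/(d(d+2))}$. Take $\delta=\lambda^{-1/24}$. ∎

We use a Littlewood–Paley decomposition **in time**,
$$w=\sum_{\lambda\ge1}w_\lambda,\qquad w_\lambda=\eta(i\partial_t/\lambda)w\quad(\lambda\ge2).$$
Here $\eta\ge0$ is even and supported in $1/2\le|\tau|\le2$, and $w_1$ is the low frequency part. For a smooth $\psi$ supported in $1/3\le|\tau|\le3$, set
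$$R^\pm_{\lambda,\psi}=\psi(i\partial_t/\lambda)D_\lambda^\pm+\lambda^{-1}\nu(i\partial_t/\lambda,h/\lambda),\qquad\nu(\tau,E)=\frac{\psi(\tau)(1-\chi(E))}{E-\tau}.$$
Write $R_\lambda^\pm=R^\pm_{\lambda,\eta}$. A nonradiating solution satisfies $(h-i\partial_t)w=F(w)$ and (2.4). So Lemma 2.1 gives
$$\|w_\lambda-R_\lambda^\pm F(w)\|_{L^\infty_{t,x}}\lesssim\lambda^{-N}.\tag{3.1}$$
We will also use
$$R_\lambda^\pm f=\lambda^{-j}R^\pm_{\lambda,\psi}(i\partial_t)^jf,\qquad\psi(\tau)=\tau^{-j}\eta(\tau).\tag{3.2}$$
Let $Y_\lambda$ be the space $L^1+L^2+L^\infty$ with the norm
$$\|z\|_{Y_\lambda}=\inf\{\lambda^{d/4}\|z_1\|_{L^1}+\|z_2\|_{L^2}+\|z_3\|_{L^\infty}:z=z_1+z_2+z_3\}.$$

**Lemma 3.2.** *Let $\lambda\ge\lambda_0(N)$ and $R=R^\pm_{\lambda,\psi}$.*

1. *We have $\|Rf\|_{L^\infty_tY_\lambda}\lesssim\lambda^{d/4}\|f\|_{L^1_uL^1}$.*
2. *Let $Y$ be $Y_\lambda$ or $L^2+L^\infty$, and let $1<r\le\infty$. If $|f|\le W^2|z|$ with $W$ a weight, then $\|Rf\|_{L^\infty_tY}\lesssim\lambda^{-\theta}\|z\|_{L^r_uY}$, where $\theta=\theta(d,r)>0$.*

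*Proof.* For $E\ge0$, the function $\nu$ is smooth, compactly supported in $\tau$, and a symbol of order $-1$ in $E$. Decompose it dyadically in $E$ and use (2.2). The second term of $R$ is then a convolution in time with operators of norm $\lesssim\langle\lambda t\rangle^{-2}$ on every $L^p$. So it maps $L^r_uY$ to $L^\infty_tY$ with norm $\lesssim\lambda^{1/r-1}$, and likewise with $L^1$ in place of $Y$. This suffices for both claims.

It remains to bound $D^\pm_\lambda f(t)$. Split the integral into unit intervals $I_j$ at distance $j\ge0$ from $t$. For $j\ge1$, the $L^\infty$ norm of the $j$-th piece is
$$\lesssim(\log\lambda)^dj^{-7/6}\|f\|_{L^1_uL^1}.\tag{3.3}$$
The piece $j=0$ is $\lesssim\lambda^{d/4}\|f\|_{L^1_uL^1}$ in $L^2$. This proves (1).

In case (2) we have $\|f\|_{L^1}\lesssim\|z\|_Y$, so (3.3) applies. Moreover, for $\|v\|_{L^2}=1$ and $g=e^{-ish}A_\lambda v$,
$$\int_{I_j}|\langle f,g\rangle|\,ds\lesssim\int_{I_j}\|z\|_Y\big(\|Wg\|_{L^2}+\lambda^{-d/4}\|g\|_{L^\infty}\big)ds.$$
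The factor in parentheses is bounded, and it is $O(\lambda^{-\theta})$ in $L^2(I_j)$ by Lemma 3.1. Hence it is $O(\lambda^{-\theta})$ in $L^{r'}(I_j)$. So every piece is $\lesssim\lambda^{-\theta}\|z\|_{L^r_uY}$ in $L^2$. Use this bound for $j\le\lambda^{\theta/2}$ and (3.3) for larger $j$. ∎

## §4 High frequencies of nonradiating solutions

Let $\mathcal N_M(\beta)$ be the set of nonradiating solutions with $\|w(t)\|_{H^1}+\|w(t)\|_{L^\infty}\le M$ for all $t$. The next lemma compares a smooth part $\beta_0$ of the nonlinearity with a possibly much rougher part $g$.

**Lemma 4.1.** *Let $N\ge2$ and $w\in\mathcal N_M(\beta_0+g)$, where $\beta_0(x,0)=0$ and $|g|\le1$. Set $F_0(w)=\beta_0(x,|w|^2)w$ and $G=g(x,|w|^2)w$. Suppose that*
$$\|R_\lambda^-G\|_{L^\infty_tY_\lambda}\le B\lambda^{-2}\quad\text{for all }\lambda\ge\lambda_0(N).$$
*Then, for such $\lambda$,*
$$\|w_\lambda\|_{L^\infty_tY_\lambda}+\lambda^\theta\|R^\pm_\lambda F_0(w)\|_{L^\infty_tY_\lambda}\lesssim B\lambda^{-2}+\lambda^{-N}.$$
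*The constant depends only on $P$, $M$, $N$ and the $C^{N+d+1}$ norm of $\beta_0$ on $\mathbb T^d\times[0,CM^2]$, with $C$ absolute.*

*Proof.* We use the telescoping formula of Meyer [Me], in the time variable:
$$F_0(w)=\sum_{\mu\ge1}L_\mu w_\mu,\qquad L_\mu=\int_0^1F_0'(w_{<\mu}+sw_\mu)\,ds.$$
Here $F_0'$ is the real derivative. The series converges in $L^\infty_t(L^1\cap L^2)$, since $\|w_\mu\|_{L^\infty_tL^2}\lesssim\mu^{-1/2}$.

Let $\Gamma_\mu(t)=\mu\langle\mu t\rangle^{-2}$ and $W_\mu=\Gamma_\mu*_t|w|$. These are weights, uniformly in $\mu$, and
$$|\partial_t^jw_{<\mu}|+|\partial_t^jw_\mu|\lesssim\mu^jW_\mu,\qquad|\partial_t^jw_\mu|\lesssim\mu^j\,\Gamma_\mu*_t|w_\mu|.$$
The function $F_0$ vanishes to third order at $0$. So the chain rule gives
$$|\partial_t^j(L_\mu w_\mu)|\lesssim\mu^jW_\mu^2\;\Gamma_\mu*_t|w_\mu|,\qquad j\le N+d.$$

Set $X_\mu=\|w_\mu\|_{L^\infty_tY_\mu}$, and note that $\|\cdot\|_{Y_\lambda}\le\max(1,\lambda/\mu)^{d/4}\|\cdot\|_{Y_\mu}$. Apply Lemma 3.2(2) and (3.2), with $j=0$ for $\mu\ge\lambda$ and $j=N+d$ for $\mu<\lambda$. We get
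$$\|R_\lambda^\pm F_0(w)\|_{L^\infty_tY_\lambda}\lesssim\lambda^{-\theta}\sum_\mu\min(1,\mu/\lambda)^{N+1}X_\mu.\tag{4.1}$$

For $\kappa>0$ let $c_\lambda=B\lambda^{-2}+\lambda^{-N}+\kappa\lambda^{-1/2}$. Then $X=\sup_\lambda X_\lambda/c_\lambda$ is finite, and
$$\sum_\mu\min(1,\mu/\lambda)^{N+1}c_\mu\lesssim c_\lambda.$$
By (3.1) and (4.1), $X_\lambda\le C(\lambda^{-\theta}X+1)c_\lambda$ for $\lambda\ge\lambda_0$. Choose $\lambda_1\ge\lambda_0$ with $C\lambda_1^{-\theta}\le1/2$. For $\lambda\le\lambda_1$ we have $X_\lambda\lesssim1\le\lambda_1^Nc_\lambda$. Thus $X\lesssim1$, uniformly in $B$ and $\kappa$. Let $\kappa\to0$ and use (4.1) again. ∎

**Lemma 4.2.** *There is $m_1=m_1(d)$ such that every $w\in\mathcal N_M(\beta)$ satisfies*
$$|\partial_t^jw|+|\nabla\partial_t^jw|\le C_1,\qquad0\le j\le d,$$
*and these derivatives are continuous. The constant $C_1$ depends only on $P$, $M$ and the $C^{m_1}$ norm of $\beta$ on $\mathbb T^d\times[0,CM^2]$.*

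*Proof.* Apply Lemma 4.1 with $g=0$, $B=0$ and $N=(d+2)^2$. Then $\|w_\lambda(t)\|_{L^1(Q)}\lesssim\lambda^{-N}$ on all unit cubes. The equation gives $|\Delta w_\lambda|\lesssim\lambda$. Interior estimates on balls of radius $\delta\le1$ yield
$$|w_\lambda|+|\nabla w_\lambda|\lesssim\delta^{-d-1}\lambda^{-N}+\delta\lambda.$$
For $\delta=\lambda^{-d-2}$ this is $O(\lambda^{-d-1})$. Each time derivative costs a factor $\lambda$, so we can sum over $\lambda$. ∎

## §5 Nonlinear argument: proof of Theorem 2.3

For $\psi\in C_0^\infty(1/4,4)$, let $K_\psi(t,x,y)$ be the kernel of $e^{-ith}\psi(h/\Lambda)A_\Lambda$. We write $K$ when $\psi=\eta$ on $(0,\infty)$, and $\tilde K$ when $\psi(E)=E^{-2}\eta(E)$. Thus $\partial_t^2\tilde K=-\Lambda^2K$.

**Lemma 5.1.** *Fix $N\ge d$ and $r>0$, and let $\Lambda\to\infty$. For $|t|\le\Lambda^{-1}$,*
$$\Lambda^{-d/2}K(t,x,y)=c_*+O(\Lambda|t|+\Lambda^{1/2}|x-y|)+o(1),\tag{5.1}$$
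*where $c_*>0$ and the $O$ constant do not depend on $N$. For $|t|+|x-y|\ge r$,*
$$|\tilde K(t,x,y)|\le o(\Lambda^{d/2})\langle t\rangle^{-7/6}.\tag{5.2}$$

*Proof.* By Lemma 2.1, $K_\psi$ differs by $O(1)$ from the kernel of $e^{-ith}\psi(h/\Lambda)$. So (5.1) follows from (2.2) and (2.3).

For $|t|\ge1$, (5.2) follows from Lemma 2.1. For $S/\Lambda\le|t|\le1$, (2.1) gives $|\tilde K|\lesssim S^{-d/2}\Lambda^{d/2}+1$. For $|t|\le S/\Lambda$ we have $|x-y|\ge r/2$, and (2.2) gives $|\tilde K|\lesssim_S1$. Since $S$ is arbitrary, (5.2) follows. ∎

For $M\in\mathbb N$, let $\mathcal O_M$ be the interior of the set of $b\in\mathc B$ for which every $w\in\mathcal N_M(\beta_*+b)$ satisfies $|\partial_t|w|^2|\le1/M$ everywhere.

**Proposition 5.2.** *$\mathcal O_M$ is dense in $\mathcal B$.*

*Proof.* Fix $b_0\in\mathcal B$ and $m\ge m_1$. We will find elements of $\mathcal O_M$ arbitrarily close to $b_0$ in $\|\cdot\|_m$.

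*First step: a grid.* Suppose $\|b-b_0\|_m\le1$ and $w\in\mathcal N_M(\beta_*+b)$. Set $\rho=|w|^2$, and suppose $|\rho_t|>1/M$ at some point. By Lemma 4.2, $|\rho_t|\ge1/(2M)$ on a spacetime ball whose radius is independent of $b$ and $w$. For each $x$ near the centre, $\rho(\cdot,x)$ sweeps a subinterval of $[0,M^2]$ of length bounded below.

Hence there are $\ell\in\mathbb N$ and $0<r<1/(2\ell)$, independent of $b$ and $w$, with the following property. Let
$$Z=\ell^{-1}\mathbb Z^d\times\{1/\ell,2/\ell,\dots,M^2\}.$$
There are $(x_0,s_0)\in Z$ and $t_0$ such that $\rho(t_0,x_0)=s_0$ and
$$|\rho_t|\ge\frac1{2M},\qquad|\rho-s_0|<\frac1{2\ell}\qquad\text{for }|t-t_0|+|x-x_0|\le r.\tag{5.3}$$

*Second step: the perturbation.* Let $\zeta\ge0$ be smooth and supported in the unit ball of $\mathbb R^{d+1}$, with $\int\zeta=1$. For $\Lambda$ large set
$$\delta=c_0/\Lambda,\qquad\epsilon=\delta^{m+1},\qquad g(x,s)=\epsilon\sum_{(y,s')\in Z}\zeta\Big(\frac{x-y}\delta,\frac{s-s'}\delta\Big).$$
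The small constant $c_0$ is fixed in the fourth step. Then $g\in\mathcal B$ and $\|g\|_m\lesssim\delta\to0$.

Put $N=m+d+2$. We claim that for $\Lambda$ large no $w$ as in the first step exists when
$$b=b_0+b'+g,\qquad\|b'\|_{N+d+1}<1/2.$$
This gives $b_0+g\in\mathcal O_M$ and proves the proposition.

Suppose such a $w$ exists. We use the notation of Lemma 4.1 with $\beta_0=\beta_*+b_0+b'$. All constants below are independent of $\Lambda$, $b'$ and $w$.

*Third step: upper bounds.* We show that
$$\|\partial_t^jG\|_{L^1_uL^1}\lesssim\epsilon\,\delta^{d+1-j},\qquad2\le j\le d.\tag{5.4}$$
If a bump is nonzero at $(x,\rho(t,x))$, then $\rho(t,x)\ge1/(2\ell)$. By Lemma 4.2 and the $L^2$ bound, only boundedly many bumps are active during any interval $I$. Each occupies a set of measure $O(\delta^d)$ in $x$.

For one bump and fixed $x$, the $j$-th time derivative of its contribution to $G$ is bounded by
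$$C\epsilon\big(\delta^{1-j}+\delta^{-j}\rho_t^2\,\mathbf 1_{|\rho-s'|\le\delta}\big).$$
Let $\Theta(s)=\int_{-\infty}^s\mathbf 1_{[s'-\delta,s'+\delta]}$, so that $0\le\Theta\le2\delta$. Then
$$\int_I\rho_t^2\,\mathbf 1_{|\rho-s'|\le\delta}\,dt=[\rho_t\Theta(\rho)]_{\partial I}-\int_I\rho_{tt}\Theta(\rho)\,dt=O(\delta).$$
This proves (5.4).

By (5.4), (3.2) and Lemma 3.2(1),
$$\|R^-_\lambda G\|_{L^\infty_tY_\lambda}\lesssim\epsilon\delta^{d+1}\Lambda^{d/4}(\Lambda/\lambda)^{j-d/4}.$$
Take $j=2$ for $\lambda\le\Lambda$ and $j=d$ for $\lambda>\Lambda$. Since $3d/4\ge2$, Lemma 4.1 applies with $B=C\epsilon\delta^{d+1}\Lambda^{d/4+2}$. Also $\Lambda^{-N}\lesssim\epsilon\delta^{d+1}$. Therefore
$$\|R^\pm_\Lambda F_0(w)\|_{L^\infty_tY_\Lambda}\lesssim\epsilon\delta^{d+1}\Lambda^{d/4-\theta}.\tag{5.5}$$

*Fourth step: the contradiction.* Define
$$\mathcal T(f)=\iint K(t_0-t,x_0,x)f(t,x)\,dx\,dt=-i\,\big[(R_\Lambda^--R_\Lambda^+)f\big](t_0,x_0).$$
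By (2.4),
$$\mathcal T(F_0(w))+\mathcal T(G)=0.\tag{5.6}$$

The function $(R_\Lambda^--R_\Lambda^+)f$ is left unchanged by $\chi(h/\Lambda)$. This operator maps $Y_\Lambda$ to $L^\infty$ with norm $\lesssim\Lambda^{d/4}$. So (5.5) gives
$$|\mathcal T(F_0(w))|\lesssim\epsilon\delta^{d+1}\Lambda^{d/2-\theta}.\tag{5.7}$$

By (5.3), only the bump centred at $(x_0,s_0)$ is active in the region $|t-t_0|+|x-x_0|\le r$. Write $G=G_0+G_1$, where $G_0$ is the restriction of $G$ to this region. Then $G_0$ is supported where $|x-x_0|\le\delta$ and $|t-t_0|\le C\delta$.

Integrate by parts twice in $t$, and use (5.2) and (5.4):
$$|\mathcal T(G_1)|=\Lambda^{-2}\Big|\iint\tilde K(t_0-t,x_0,x)\,\partial_t^2G_1\Big|=o\big(\epsilon\delta^{d+1}\Lambda^{d/2}\big).\tag{5.8}$$

On the support of $G_0$, Lemma 4.2, (5.1) and $|w(t_0,x_0)|^2\ge1/\ell$ give
$$K(t_0-t,x_0,x)\,w(t,x)=c_*\Lambda^{d/2}w(t_0,x_0)\big(1+O(c_0)+o(1)\big).$$
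Fix $c_0$ so that the $O(c_0)$ term has modulus at most $1/4$. The change of variable $t\mapsto\rho(t,x)$ shows that the integral of $g(x,\rho)$ over the region is at least $\epsilon\delta^{d+1}/\sup|\rho_t|$. As $g\ge0$,
$$|\mathcal T(G_0)|\gtrsim\epsilon\delta^{d+1}\Lambda^{d/2}.$$
For $\Lambda$ large this contradicts (5.6)–(5.8). ∎

*Proof of Theorem 2.3.* By Baire's theorem, $\mathcal G=\bigcap_M\mathcal O_M$ is a dense $G_\delta$. Let $b\in\mathcal G$ and let $w\neq0$ be as in the theorem. It belongs to $\mathcal N_M$ for all large $M$, so $\rho=|w|^2$ is independent of $t$.

On $U=\{\rho>0\}$ write $w(t,x)=e^{i\vartheta(t,x)}\phi(x)$, where $\phi=w(0)$ and $\vartheta=\int_0^t\operatorname{Im}(w_t/w)$. The current $\operatorname{Im}(\bar w\nabla w)$ is divergence free at all times. Comparing times $t$ and $0$, we get on $U$
$$\operatorname{div}(\rho\nabla\vartheta)=0,\qquad\sqrt\rho\,|\nabla\vartheta|\le|\nabla w(t)|+|\nabla\phi|\in L^2.$$

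Test this equation with $\Xi(|\phi|/\kappa)\arctan\vartheta$, where $\Xi\ge0$ is smooth, vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$. The test function has compact support in $U$, since $\phi$ is Lipschitz and in $L^2$. We obtain
$$\int_{|\phi|>2\kappa}\frac{\rho|\nabla\vartheta|^2}{1+\vartheta^2}\lesssim\int_{\kappa<|\phi|<2\kappa}\sqrt\rho\,|\nabla\vartheta|\,|\nabla\phi|\to0\quad\text{as }\kappa\to0 .$$
So $\vartheta$ is independent of $x$ on each component of $U$. By (1.1) it equals $\omega t$ there, for some $\omega$.

Fix one such $\omega$, and let $U_\omega$ be the union of the corresponding components. The time averages of $e^{-i\omega t}w$ converge in $L^2$ to $v=\phi\mathbf 1_{U_\omega}\neq0$. This function solves $(h+\omega-\beta(x,\rho))v=0$. By unique continuation for bounded potentials, $v$ cannot vanish on an open set. Hence $U_\omega=U$. ∎

## §6 Proof of Theorem 1.1

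From now on $b\in\mathcal G$ and $u$ satisfies (H3).

**Lemma 6.1.** *The limit profiles of $u$ are uniformly bounded in $L^\infty_{t,x}$.*

*Proof.* Case (c) is immediate.

*Case (a).* The subcritical local theory [Ca, Ch. 4] gives $u\in L^q_uL^\infty$ for all $q<4$. A limit profile $w$ inherits this bound. Let $Y=L^2+L^\infty$, and suppose
$$\|w(t+\tau)-w(t)\|_Y\lesssim|\tau|^\alpha$$
for some $\alpha<1$. This holds for $\alpha=1/2$.

By (1.2), $|F(w(t+\tau))-F(w(t))|\le W^2z$, where $W$ is a weight uniformly in $\tau$ and
$$z=C\big(1+\|w(t)\|_{L^\infty}+\|w(t+\tau)\|_{L^\infty}\big)^{2\gamma}|w(t+\tau)-w(t)|.$$
Since $2\gamma<4$, we have $\|z\|_{L^r_uY}\lesssim|\tau|^\alpha$ for a fixed $r>1$.

Now $R^-_\lambda=R^-_{\lambda,\psi}\eta(i\partial_t/\lambda)$ if $\psi=1$ on the support of $\eta$, and the kernel of $\eta(i\partial_t/\lambda)$ has mean zero. So (3.1) and Lemma 3.2(2) give
$$\|w_\lambda\|_{L^\infty_tY}\lesssim\lambda^{-\alpha-\theta}+\lambda^{-2},$$
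with $\theta$ independent of $\alpha$. After finitely many iterations, $w_t\in L^\infty_tY$.

For each $t$, the equation $hw=F(w)+iw_t$ is then a subcritical elliptic equation with a source uniformly in $L^2_{loc}$. The standard bootstrap bounds $w(t)$ in $H^2$ on unit balls, hence in $L^\infty$.

*Case (b).* Suppose $z\in L^\infty_tL^2$ solves $iz_t-hz+f_1+f_2=0$. Suppose also that $|f_1|\le W^2|z|$ for a weight $W$, and that $e^{ith}z(t)\rightharpoonup0$ as $t\to\pm\infty$. We claim
$$\|z\|_{L^\infty_tL^2}\lesssim\|z\|_{L^\infty_tH^{-1}}+\|f_2\|_{L^\infty_tL^1}+\|f_2\|_{L^2_uL^{10/7}}.\tag{6.1}$$

Let $z_>$ be a smooth localization of $z(t)$ to $h\gtrsim\lambda$. Split its Duhamel integrals from $\pm\infty$ as $z_>=p^\pm+q^\pm$, where $p^\pm$ is the part with $|s-t|\le S$. Lemma 3.1, summed dyadically, and the endpoint Strichartz estimate [KT] give
$$\|p^\pm\|_{L^2}\lesssim S\lambda^{-\theta}\|z\|_{L^\infty_tL^2}+S\|f_2\|_{L^2_uL^{10/7}}.$$
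By (2.1), $|\langle q^+,q^-\rangle|\lesssim S^{-1/2}\|f_1+f_2\|^2_{L^\infty_tL^1}$. Expanding $\langle z_>-p^+,z_>-p^-\rangle$, we find
$$\|z_>\|_{L^2}\lesssim\|p^+\|_{L^2}+\|p^-\|_{L^2}+|\langle q^+,q^-\rangle|^{1/2}.$$
Choosing first $S$ and then $\lambda$ large gives (6.1).

Let $\delta_\tau$ and $\delta_y$ denote difference quotients in $t$ and $x$. By (1.2) with $\gamma=0$, we have $\delta_\tau F(w)=L\,\delta_\tau w$, where $|L|\le W^2$ and
$$|\delta_yL|\lesssim|\delta_yw(t)|+|\delta_yw(t+\tau)|+W^2.$$
Lemma 2.2 and (6.1) for $z=\delta_\tau w$ give $w_t\in L^\infty_tL^2$, hence $w\in L^\infty_tH^2$. By the Strichartz estimate, $\delta_\tau w$ is also bounded in $L^2_uL^{10/3}$.

Next apply (6.1) to $z=\delta_y\delta_\tau w$, with $f_2=(\delta_yL)\delta_\tau w$. The right side is bounded, because $\delta_yL$ is bounded in $L^\infty_t(L^2\cap L^{5/2})$. Thus $w_t\in L^\infty_tH^1$, and $w$ is bounded in $H^3(\mathbb R^5)\subset L^\infty$. ∎

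By Theorem 2.3 and Lemmas 2.2 and 6.1, every nonzero limit profile has the form $e^{i\omega t}\phi$.

**Lemma 6.2.** *There is $m_0>0$ such that all these $\phi$ satisfy $\|\phi\|_{L^2}\ge m_0$.*

*Proof.* The $\phi$ are uniformly bounded and, by Lemma 4.2, uniformly Lipschitz. They satisfy $|F(\phi)|\lesssim|\phi|^3$ and
$$e^{i\omega t}\phi=e^{-ith}\phi+i\int_0^te^{-i(t-s)h}e^{i\omega s}F(\phi)\,ds.\tag{6.2}$$

If $d\ge4$ then $a>1$. Letting $t\to\infty$ in (6.2), we get
$$\|\phi\|_{L^2+L^\infty}\lesssim\|F(\phi)\|_{L^1\cap L^2}\lesssim\|\phi\|^2_{L^2\cap L^\infty}\|\phi\|_{L^2+L^\infty}.$$
So $\|\phi\|_{L^2\cap L^\infty}\gtrsim1$, and the Lipschitz bound gives the claim.

If $d=3$, then $\|e^{-ith}\|_{4/3\to4}\lesssim\max(|t|^{-3/4},|t|^{-1/2})$. The $TT^*$ argument gives $\int_0^T\|e^{-ith}\phi\|_{L^4}dt\lesssim T^{3/4}\|\phi\|_{L^2}$ for $T\ge1$. Set $X=\|\phi\|_{L^4}$, and average the $L^4$ norm of (6.2) over $[0,T]$:
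$$X\le CT^{-1/4}\|\phi\|_{L^2}+CT^{1/2}X^3.$$
If $2CX^2\ge1$, the $L^\infty$ bound gives the claim. Otherwise take $T^{1/2}=(2CX^2)^{-1}$, which gives $X\lesssim X\|\phi\|_{L^2}$. ∎

*Proof of Theorem 1.1.* Start from $r_n=u(t_n)$. If some lattice translates $r_n(\cdot+y_n)$ have a nonzero weak limit $\phi$ along a subsequence, subtract $\phi(\cdot-y_n)$ from $r_n$ and repeat.

Each new sequence $y_n$ diverges from the earlier ones, since along those $r_n$ tends weakly to $0$. So $\phi$ is also the weak limit of $u(t_n,\cdot+y_n)$. It is therefore the value at $t=0$ of a limit profile, hence a bound state with $\|\phi\|_{L^2}\ge m_0$.

The masses decouple, so the process stops after at most $J_0=\|u(0)\|_{L^2}^2/m_0^2$ steps. At that point all translates of $r_n$ tend weakly to $0$. The vanishing lemma of Lions [L] gives $\|r_n\|_{L^q}\to0$. ∎

## §7 Proof of Theorem 1.2

Now $a>2$ and we are in case (b) or (c). With $W=\min(|u|,1)$,
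$$|F(u)|+|\nabla F(u)|\lesssim W^2(|u|+|\nabla u|).\tag{7.1}$$
We use the scalar product $(f,g)=\langle h^{1/2}f,h^{1/2}g\rangle$ on $H^1$. As in Lemma 2.2, $e^{ith}u(t)$ has a weak limit $u_+\in H^1$. Set $v(t)=u(t)-e^{-ith}u_+$.

*First step: double Duhamel.* For $1\le S\le t$,
$$e^{i(t+S)h}v(t+S)=-i\int_{t+S}^\infty e^{ish}F(u)\,ds,$$
$$e^{i(t-S)h}v(t-S)=u(0)-u_+ +i\int_0^{t-S}e^{ish}F(u)\,ds.$$
The first integral converges weakly, and it tends weakly to $0$ as $t\to\infty$.

Choose $p>1$ with $a'=a(2/p-1)>2$. By (7.1), $\|h^{1/2}F(u)\|_{L^p}\lesssim\|F(u)\|_{W^{1,p}}\lesssim1$. By (2.1), $\|e^{-ith}\|_{p\to p'}\lesssim|t|^{-a'}$ for $|t|\ge1$. Pairing the two formulas, we get
$$\limsup_{t\to\infty}\big|\big(e^{iSh}v(t+S),e^{-iSh}v(t-S)\big)\big|\lesssim S^{2-a'}.\tag{7.2}$$

*Second step: bounded times.* Consider a decomposition (1.3) from §6. Let $\omega_j$ be the frequency of $\phi_j$, and set
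$$w_n^j(s)=e^{i\omega_js}\phi_j(\cdot-y_n^j),\qquad z_n=r_n-e^{-it_nh}u_+.$$
A limit profile which vanishes at time $0$ vanishes at all times. So for each fixed $s$, all translates of $u(t_n+s)-\sum_jw_n^j(s)$ tend weakly to $0$, and this difference tends to $0$ in $L^q$. It follows that
$$f_n(s)=F(u(t_n+s))-\sum_jF(w_n^j(s))\to0\quad\text{boundedly in }L^2 .$$

Let $\psi\in C_0^\infty(0,\infty)$. Write $\psi(h/\lambda)=\lambda^{-1}h\,\psi_1(h/\lambda)$ and integrate by parts once. By duality, (7.1) and Lemma 3.1,
$$\Big\|\psi(h/\lambda)\int_Ie^{ish}F(u)\,ds\Big\|_{L^2}\lesssim\lambda^{-1/2-\theta}.$$
The same holds for each $w_n^j$. Hence $\int_0^{\pm S}e^{ish}f_n\,ds$ is bounded in $H^{1+\theta}$. It tends to $0$ in $L^2$, so it tends to $0$ in $H^1$. By Duhamel's formula,
$$e^{\pm iSh}v(t_n\pm S)=\sum_je^{\pm iSh}w_n^j(\pm S)+z_n+o_{H^1}(1).$$

*Third step: conclusion.* We have $z_n(\cdot+y_n^j)\rightharpoonup0$ for each $j$, and the $y_n^j$ diverge from one another. So (7.2) becomes
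$$\limsup_n\Big|(z_n,z_n)+\sum_je^{2i\omega_jS}(e^{2iSh}\phi_j,\phi_j)\Big|\lesssim S^{2-a'}.$$
Let $S\to\infty$. Since $e^{2iSh}\phi_j\rightharpoonup0$, we obtain $z_n\to0$ in $H^1$. ∎

**Remark (asymptotic stability).** In cases (a) and (b), $m_0$ depends on $u$ only through its $H^1$ bound. Suppose $e^{i\omega_0t}\phi$ is orbitally stable and $u(0)$ is close to $\phi$. Then no profile can escape to infinity, so $J=1$ and we may take $y_n^1=0$.

Suppose further that the bound states near $\phi$ form, up to phase, a curve $\phi_\omega$. Then $u(t)-e^{i\vartheta(t)}\phi_{\omega(t)}\to0$ in $L^q$ for suitable $\vartheta(t)$ and $\omega(t)$. In case (b), Theorem 1.2 also gives $\|\phi_{\omega(t)}\|_{L^2}^2\to\|u(0)\|_{L^2}^2-\|u_+\|_{L^2}^2$. If the mass is strictly monotone in $\omega$, then $\omega(t)$ has a limit $\omega_+$ and
$$\|u(t)-e^{i\vartheta(t)}\phi_{\omega_+}-e^{-ith}u_+\|_{H^1}\to0 .$$

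## §8 Bloch functions and proof of Lemma 2.1

Let $H=-\partial_x^2+P$ be one of the $h_j$, and let $H_k=(-i\partial_x+k)^2+P$ on $L^2(\mathbb T)$. For $k\notin\pi\mathbb Z$, let $E(k)$ be the eigenvalue of $H_k$ whose rank is that of $k^2$ among the numbers $(k+2\pi l)^2$, $l\in\mathbb Z$. Let $m(x,k)$ be a normalized eigenfunction.

Then $E$ is even and increasing in $|k|$, $E(k)=k^2+O(1)$, and $|m|\lesssim\langle k\rangle$. The kernel of $\psi(H)$ is
$$\frac1{2\pi}\int\psi(E(k))e^{ik(x-y)}\alpha(k,x,y)\,dk,\qquad\alpha=m(x,k)\overline{m(y,k)};\tag{8.1}$$
see [C1, §3]. Finer versions of the next lemma are in [C1, §4].

**Lemma 8.1.** *Fix $L$. For $|k|$ large with $\operatorname{dist}(k,\pi\mathbb Z)\ge|k|^{-L}$,*
$$E'(k)=2k+O(1),\qquad E''(k)\ge1,\qquad|\alpha|+|\partial_k\alpha|\lesssim1.$$

*Proof.* Set $m_0=1$ and $c_j=\int_0^1Pm_j$. Define periodic functions $m_{j+1}$ of mean zero by
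$$-2im_{j+1}'=m_j''-Pm_j+\sum_{l\le j}c_lm_{j-l}.$$
Then $m^J=\sum_{j\le J}m_jk^{-j}$ and $E^J=k^2+\sum_{j<J}c_jk^{-j}$ satisfy $(H_k-E^J)m^J=O(|k|^{-J})$. Selfadjointness shows that $E^J$ is real, and complex conjugation shows that it is even.

Let $k'\in k+2\pi\mathbb Z$ be closest to $-k$. Only the eigenvalues with the ranks of $k^2$ and $k'^2$ can lie within distance $|k|$ of $k^2$. The quasimodes for $k$ and $k'$ give approximate eigenvalues with $|E^J(k)-E^J(k')|\gtrsim|k|^{-L}$.

So for $J$ large, $E(k)$ is separated from the rest of the spectrum by $c|k|^{-L}$. The function $\alpha$ and the eigenvalue $E$ differ by $O(|k|^{C-J})$ from the corresponding quantities for the normalized quasimode, with $C=C(L)$. By perturbation theory, their $k$ derivatives of order at most $4$ are $O(|k|^C)$.

Apply these bounds with $L+1$ in place of $L$, and interpolate on intervals of length $|k|^{-L-1}$. For $J$ large, the first two derivatives of the differences tend to $0$. The stated bounds are evident for the quasimode. ∎

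*Proof of Lemma 2.1.* Choose $\chi_0\in C_0^\infty(-1,1/(8d))$ and $\chi_1\in C_0^\infty(0,\infty)$ with $\chi_0+\chi_1=1$ on $[0,8]$. Let $L=2(N+d)$, and let $\pi_j$ be the spectral projection of $h_j$ corresponding to $\operatorname{dist}(k,\pi\mathbb Z)\ge\lambda^{-L}$. Set
$$\Pi_\lambda=\prod_{j=1}^d\big(\chi_0(h_j/\lambda)+\chi_1(h_j/\lambda)\pi_j\big).$$

Replacing every $\pi_j$ by $1$ turns $A_\lambda$ into $\chi(h/\lambda)$. In one variable, (8.1) gives $\|\chi_1(h_j/\lambda)(1-\pi_j)\|_{2\to\infty}\lesssim\lambda^{1-L/2}$, while the other factors have norm $\lesssim\lambda$. This proves the first estimate.

Next consider (8.1) for $e^{-ith_j}\chi_1(h_j/\lambda)\pi_j$ with $|t|\ge1$. It is a sum of integrals over $O(\lambda^{1/2})$ intervals, on which Lemma 8.1 applies with exponent $3L$. Let $k_*=(x-y)/(2t)$. By van der Corput's lemma, the intervals within distance $O(1)$ of $k_*$ contribute $O(|t|^{-1/2})$. An interval at large distance $n$ from $k_*$ contributes $O(1/(n|t|))$. Therefore
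$$\|e^{-ith_j}\chi_1(h_j/\lambda)\pi_j\|_{1\to\infty}\lesssim|t|^{-1/2}\log\lambda .$$

The factors $e^{-ith_j}\chi_0(h_j/\lambda)$ have norm $\lesssim|t|^{-1/3}$. Since $\chi(h/\lambda)\prod_j\chi_0(h_j/\lambda)=0$, each nonzero term of $A_\lambda$ contains a factor with $\chi_1$. As $\frac12+\frac{d-1}3\ge\frac76$, the second estimate follows. ∎
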